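\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\KN}[1]{|||#1|||_{KN}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\mb}{\overline{m}}
\newcommand{\vv}{\mathbf{v}}

\title[Optimal Kakeya-Nikodym bounds]{Kakeya-Nikodym Bounds of Eigenfunctions with the Optimal Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every $2<q<\frac{2(d+1)}{d-1}$ and every compact $d$-dimensional manifold, we find the optimal power of the Kakeya-Nikodym norm in $L^q$ bounds for quasimodes. When $q>\frac{2(d+2)}d$ it is $d-1$ times the power obtained by Blair and Sogge and by Gao, Wu, and Xi, and it is attained. For smaller $q$ it is $1-\frac2q$, which we reach up to an arbitrarily small loss, and exactly on surfaces. In particular, the Blair-Sogge inequality holds for all $q>\frac{2d}{d-1}$ in this range, and their $L^4$ bound on surfaces holds without the logarithm. The main step is a weighted bilinear estimate, proved by decoupling in one dimension less than expected.
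\end{abstract}
\maketitle

\section{Introduction and main results}
Consider a smooth compact Riemannian manifold $(M,g)$ without boundary, of dimension $d\ge2$, with Laplacian $\Delta_g\le0$. By a family of quasimodes we mean functions $\psi_h$, $0<h\le1$, such that
\begin{equation}\label{quasi}
\|\psi_h\|_{L^2(M)}=1,\qquad \|(h^2\Delta_g+1)\psi_h\|_{L^2(M)}=O(h).
\end{equation}
This includes normalized eigenfunctions of frequency $1/h$, spectral clusters of bounded width, and the admissible quasimodes of \cite{BS17}. Put
\[
q_0=\frac{2(d+2)}d,\qquad q_c=\frac{2(d+1)}{d-1},\qquad \delta(q)=\frac{d-1}2\Big(\frac12-\frac1q\Big).
\]
For $2\le q\le q_c$, Sogge's universal bound \cite{So88} (see \cite{KTZ} for quasimodes) reads $\|\psi_h\|_{L^q}\lesssim h^{-\delta(q)}$. It is attained by modes living within distance $h^{1/2}$ of a geodesic. Such concentration is measured by the Kakeya-Nikodym norm
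\[
\KN{\psi_h}^2=\sup_{\gamma\in\varPi}\int_{\mathcal T_{h^{1/2}}(\gamma)}|\psi_h|^2\,dV_g,
\]
where $\varPi$ is the set of geodesic segments of length one and $\mathcal T_r(\gamma)$ is the $r$-neighborhood of $\gamma$. Covering $M$ by tubes shows that $h^{\frac{d-1}4}\lesssim\KN{\psi_h}\le1$. The inequality
\begin{equation}\label{general}
\|\psi_h\|_{L^q(M)}\lesssim h^{-\delta(q)}\KN{\psi_h}^{\theta}
\end{equation}
therefore becomes stronger as $\theta$ increases. We determine how large $\theta$ can be.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and let $\psi_h$ satisfy \eqref{quasi}. If $q_0<q<q_c$, then
\begin{equation}\label{high}
\|\psi_h\|_{L^q(M)}\lesssim h^{-\delta(q)}\KN{\psi_h}^{\frac{2(d+1)}q-(d-1)}.
\end{equation}
If $2<q\le q_0$, then for every $\e>0$,
\begin{equation}\label{low}
\|\psi_h\|_{L^q(M)}\lesssim_\e h^{-\delta(q)}\KN{\psi_h}^{1-\frac2q-\e}.
\end{equation}
When $d=2$, \eqref{low} holds with $\e=0$, and in particular
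\begin{equation}\label{L4}
\|\psi_h\|_{L^4(M)}\lesssim h^{-\frac18}\KN{\psi_h}^{\frac12}.
\end{equation}
On no manifold does \eqref{general} hold for all quasimodes with $\theta$ larger than
\[
\theta(q):=\min\Big(1-\frac2q,\ \frac{2(d+1)}q-(d-1)\Big).
\]
\end{theorem}

Inequalities of the form \eqref{general} originate in the work of Bourgain \cite{Bo} and Sogge \cite{So11} on surfaces, and were developed by Blair and Sogge in \cite{BS15a}, \cite{BS15b}, \cite{BS17}. The main theorem of \cite{BS17} is \eqref{general} with
\[
\theta=\theta_{BS}(q):=\frac{2(d+1)}{q(d-1)}-1,\qquad q_0<q<q_c,
\]
together with a version of \eqref{L4} having an extra factor $|\log h|^{1/2}$. The range $\frac{2d}{d-1}\le q\le q_0$, $d\ge3$, was left open there. The strongest later result known to us is due to Gao, Wu, and Xi \cite{GWX}. With a loss of $h^{-\e}$, they obtain the same power $\theta_{BS}(q)$ for $q\ge\frac{2(3d+1)}{3d-3}$, and for $q\ge\frac{2(3d+2)}{3d-2}$ in constant curvature.

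The exponent in \eqref{high} is $(d-1)\theta_{BS}(q)$, and $1-\frac2q>\theta_{BS}(q)$ precisely when $q>\frac{2d}{d-1}$. So for $d\ge3$, Theorem \ref{thm:main} improves on these results, and on their interpolants with $L^2$, at every $q\in(2,q_c)$. It also gives the inequality of \cite{BS17}, with no loss, for all $\frac{2d}{d-1}<q<q_c$. For $d=2$ the new assertion is \eqref{L4}, the endpoint bound anticipated in \cite[\S1]{BS15b}. We do not know whether $\e$ can be dropped from \eqref{low} when $d\ge3$.

Both \cite{BS17} and \cite{GWX} pass through a smaller, microlocal Kakeya-Nikodym norm (see also \cite{Bl}). For that norm it is shown in \cite{GWX} that the threshold $\frac{2(3d+1)}{3d-3}$ cannot be lowered on general manifolds, and we make no claim about it. The norm $\KN{\cdot}$ also counts the mass which crosses a tube transversally, and our gain comes from using this mass.

Any power saving in $\KN{\psi_h}$ now yields better $L^q$ bounds. For example, for Hecke-Maass forms on compact arithmetic congruence hyperbolic $3$-manifolds, Hou proved $\KN{\psi_h}\lesssim h^{\frac1{20}-\e}$ (see \cite[\S1.2]{GWX}). With \eqref{low} this gives
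\[
\|\psi_h\|_{L^q(M)}\lesssim_\e h^{-\frac9{10}(\frac12-\frac1q)-\e},\qquad 2<q\le\tfrac{10}3,
\]
whereas \cite{GWX} has $\frac{37}{40}$ in place of $\frac9{10}$, for $q\le\frac{22}7$.

Here is the idea behind the proof. The weighted form of refined decoupling \cite{GIOW}, \cite{CIW}, \cite{CLPY} bounds $\int|v|^2w^{2/(d+1)}$, for a free wave $v$ in $\RR^d$, in terms of the averages of $w$ over tubes. Suppose that $w=|u|^2$, with $u$ a wave transversal to $v$. The average of $w$ over a short tube parallel to $v$ hardly changes when the tube slides along itself, or in the direction in which $u$ travels. So it is locally independent of one \emph{spatial} variable, and we can pass to slightly longer tubes by decoupling in $\RR^{d-1}$. This raises the power $\frac2{d+1}$ to $\frac2d$, which corresponds to $q_0$. The resulting estimate, Theorem \ref{thm:bilinear}, takes the place of the bilinear theorems of Tao \cite{Tao} and Lee \cite{Lee} in the scheme of \cite{BS17}. Freezing the coefficients between neighboring scales is a device from \cite{BHS}, \cite{ILX}, and freezing the direction of a projection in this way was suggested by \cite{HS}. Refined decoupling was first applied to Kakeya-Nikodym bounds in \cite{GWX}. The only deep result we quote is the Bourgain-Demeter theorem \cite{BD}.

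\begin{remark}\label{rem:sharp}
Two standard examples prove the last assertion of Theorem \ref{thm:main}. If $t$ is a local solution of $|dt|_g=1$ and $\chi$ is a bump function, a multiple of $\chi e^{it/h}$ satisfies \eqref{quasi}. It has $\|\psi_h\|_{L^q}\approx1$ and $\KN{\psi_h}\approx h^{\frac{d-1}4}$, which forces $\theta\le1-\frac2q$. Next, in normal coordinates, take a multiple of
\[
h^{-\frac{d-1}2}\chi(x)\int_{\mathbb S^{d-1}}e^{ix\cdot\omega/h}\,d\omega,\qquad \chi(0)=1.
\]
This satisfies \eqref{quasi}, because on radial functions $\Delta_g$ differs from the flat Laplacian by $O(|x|)\partial_{|x|}$. It is $O((h+|x|)^{-\frac{d-1}2})$, and of size $h^{-\frac{d-1}2}$ for $|x|\ll h$. Hence $\KN{\psi_h}^2\lesssim h^{1/2}|\log h|$, while
\[
\|\psi_h\|_{L^q}\gtrsim h^{\frac dq-\frac{d-1}2}=h^{-\delta(q)}(h^{\frac14})^{\frac{2(d+1)}q-(d-1)}.
\]
This forces $\theta\le\frac{2(d+1)}q-(d-1)$.
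\end{remark}

\subsection*{Outline of the paper}
Section \ref{sec:semi} converts the problem to one for an evolution equation and sets up a calculus of weights on phase space. In \S\ref{sec:outline} we state an almost orthogonality theorem and the weighted bilinear estimate, and deduce Theorem \ref{thm:main} for $d\ge3$ from them. They are proved in \S\ref{sec:ao} and \S\ref{sec:bilinear}. The bound \eqref{L4} is proved in \S\ref{sec:two}.

\section{Semiclassical analysis}\label{sec:semi}
\begin{notation}
Let $n=d-1$, $\Lambda=h^{-1/2}$ and $\kappa=\KN{\psi_h}^2$, so that $\Lambda^{-n}\lesssim\kappa\le1$. We may assume that $h$ is small. We write $q=2+2s$ and $s_0=\frac2d$, so that $q_0<q<q_c$ means $s_0<s<\frac2n$. Points of $\RR^{2n}$ are denoted by $z=(x,\xi)$ or $\zeta=(y,\eta)$. For a function $\varphi$ on $\RR^n$ and $\rho,\nu>0$, put
\[
\varphi_\rho=\rho^{-\frac n2}\varphi(\cdot/\rho),\qquad \tau_z\varphi(y)=e^{i\xi\cdot(y-x)}\varphi(y-x),\qquad \br z_{\rho,\nu}=1+\frac{|x|}\rho+\frac{|\xi|}\nu .
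\]
A \emph{window} is a function ranging over a bounded subset of $\mathcal S(\RR^n)$. Let $\phi$ be the positive multiple of $e^{-|y|^2/2}$ for which the wave packet transform
\[
T_\rho g(z)=\br{g,\tau_z\phi_\rho}
\]
is an isometry from $L^2(\RR^n)$ to $L^2(\RR^{2n})$. After \S\ref{ss:red} the letter $g$ denotes a function.
\end{notation}

\subsection{Preliminary reductions}\label{ss:red}
By H\"older's inequality, it is enough to prove \eqref{high} for $d\ge3$ and \eqref{L4} for $d=2$. Indeed, \eqref{low} follows by interpolating $L^2$ with \eqref{high} at an exponent close to $q_0$. For $d=2$ we interpolate \eqref{L4} with $L^2$ and with the universal $L^6$ bound.

We microlocalize as in \cite{KTZ}, \cite{BS17}. The part of $\psi_h$ away from $S^*M$ is $O(h)$ in $H^2_h$ by ellipticity. Its $L^q$ norm is $O(h^{1-\frac d{d+1}})$ by Sobolev embedding. This is acceptable, as $h^{-\delta(q)}\KN{\psi_h}^{\theta(q)}\gtrsim1$. So it suffices to treat $B\psi_h$, where $B$ is an $h$-pseudodifferential operator localized to a small neighborhood of a point of $S^*M$. The kernel of $B$ is $O(h^{-d}(1+d_g/h)^{-\infty})$, and thus $\KN{B\psi_h}^2\lesssim\kappa$.

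Take Fermi coordinates $(t,x)\in\RR\times\RR^n$ in which the metric is $dt^2+g_{ij}dx^idx^j$ and the given point is the covector $dt$ at the origin. Near it, $h^2\Delta_g+1$ is to leading order an elliptic multiple of $hD_t+p^w(t,x,hD_x)$, with $p=-(1-g^{ij}\xi_i\xi_j)^{1/2}$. Therefore $(hD_t+p^w)B\psi_h=O_{L^2}(h)$. The bicharacteristics of $p$ project to geodesics parametrized by $t$.

Let $\chi$ be a bump function equal to $1$ on the unit ball and supported in its double. Let $p_2$ be the second order Taylor polynomial of $p(t,\cdot)$ at $z=0$, and replace $p$ by $p_2+\chi(z/c_0)(p-p_2)$. If $c_0$ is small, then $p_{\xi\xi}$ is uniformly positive definite for $|t|\le c_0$ and all $z$. Now fix $c_1\ll c_0$, let $I=[-c_1,c_1]$, and let $B$ be localized on a scale much smaller than $c_1$. All times below lie in $2I$. Define
\[
a(t,z)=\Lambda^2p(t,z/\Lambda),\qquad u=\chi\Big(\frac{2D_x}{c_1\Lambda}\Big)\big[h^{\frac n4}(B\psi_h)(t,h^{\frac12}x)\big],\qquad f=(\partial_t+ia^w)u,
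\]
where $a^w=a^w(t,x,D_x)$. The frequency cutoff has an effect of size $O(h^\infty)$, so $\|B\psi_h\|_{L^q}\lesssim h^{-\delta(q)}\|u\|_{L^q}+O(h^\infty)$. We must show that
\begin{align}
\|u\|_{L^q}^q&\lesssim\kappa^{2-ns}&&\text{if } n\ge2,\ s_0<s<\tfrac2n,\label{goal}\\
\|u\|_{L^4}^4&\lesssim\kappa&&\text{if } n=1.\label{goal2}
\end{align}

Let $S(t,t')$ be the unitary propagator of $\partial_t+ia^w$. We call $v(t)=S(t,0)g$ a \emph{free solution}, and write $\|v\|=\|g\|_{L^2}$. Let $\Phi_{t,t'}$ be the Hamiltonian flow of $a$, which preserves measure. A trajectory $z(t)=(x(t),\xi(t))$ is \emph{inner} if $|z(0)|\le c_0\Lambda/2$, and \emph{outer} otherwise. Inner trajectories stay where $p$ was not modified, so they correspond to geodesics. Outer ones stay in $|z|\ge c_0\Lambda/4$. We use only the following properties of $u$.
\begin{itemize}
\item[(U1)] $u$ and $f$ vanish for $t\notin I$, $\|f\|_{L^2}\lesssim1$, and $u(t)=\int_{t'<t}S(t,t')f(t')\,dt'$.
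\item[(U2)] $\widehat{u(t)}$ is supported in $|\xi|\le c_1\Lambda$. Both $T_1u(t)$ and $T_1f(t)$ are $O(\Lambda^{-\infty})$ in $L^2(\{|z|\ge c_1\Lambda\})$.
\item[(U3)] $\iint(1+|y-x(t)|)^{-n-1}|u(t,y)|^2\,dy\,dt\lesssim\kappa$ for every inner trajectory.
\end{itemize}
The last holds because a geodesic tube of radius $2^jh^{1/2}$ is covered by $O(2^{jn})$ tubes of radius $h^{1/2}$.

The third derivatives of $a$ in $z$ are supported in $|z|\lesssim\Lambda$, where trajectories have speed $O(\Lambda)$. So for every trajectory,
\begin{equation}\label{symbol}
|\partial_z^\gamma a|\lesssim_\gamma\Lambda^{2-|\gamma|}\quad(|\gamma|\ge2),\qquad
\Big|\frac d{dt}(\partial_z^2a)(t,z(t)+\zeta)\Big|\lesssim1\quad(|\zeta|\le\Lambda).
\end{equation}
The difference $\zeta(t)=(y(t),\eta(t))$ of two trajectories obeys $|\dot\zeta|\lesssim|\zeta|$. Together with the positivity of $a_{\xi\xi}$ and the smallness of $c_1$, this gives
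\begin{gather}
\br{\zeta(t)}_{\rho,\nu}\lesssim(1+\nu|t-t'|/\rho)\br{\zeta(t')}_{\rho,\nu}\qquad\text{if }\rho\le1\le\nu,\label{lip}\\
|y(t)|\approx|t-t'|\,|\eta(t')|\qquad\text{if }y(t')=0.\label{spread}
\end{gather}

\subsection{Wave packets and temperate weights}
Given a trajectory $z(t)$, there is a real function $\vartheta(t)$ such that the substitution $v(t)=e^{i\vartheta(t)}\tau_{z(t)}\tilde v(t)$ turns $a$ into
\[
\tilde a(t,\zeta)=a(t,z(t)+\zeta)-a(t,z(t))-\nabla_za(t,z(t))\cdot\zeta .
\]
We call this the frame of $z(t)$. Measuring space in units of $\rho$ and time in units of $\rho^2$ then turns $\tilde a$ into
\begin{equation}\label{bdef}
b(r,y,\eta)=\rho^2\tilde a(t_0+\rho^2r,\rho y,\eta/\rho).
\end{equation}
This symbol vanishes to second order at $\zeta=0$, and by \eqref{symbol},
\begin{equation}\label{bbound}
|\partial_y^\gamma\partial_\eta^{\gamma'}b|\lesssim\rho^{2|\gamma|}(\rho\Lambda)^{2-|\gamma|-|\gamma'|},\qquad|\gamma|+|\gamma'|\ge2 .
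\end{equation}
Let $\|\varphi\|_{(k)}=\sum_{|\gamma|+|\gamma'|\le k}\|y^\gamma D^{\gamma'}\varphi\|_{L^2}$. The next lemma is well known; compare \cite{KT}.

\begin{lemma}\label{lem:packet}
Let $\Lambda^{-1}\le\rho\le1$ and $|t-t'|\lesssim\rho^2$. If $\varphi$ is a window, then $S(t,t')\tau_z\varphi_\rho=\tau_{\Phi_{t,t'}z}\tilde\varphi_\rho$ for a window $\tilde\varphi$. Moreover,
\begin{equation}\label{disp}
\|S(t,t')\|_{L^1\to L^\infty}\lesssim|t-t'|^{-n/2}\qquad\text{if }|t-t'|\ge\Lambda^{-2}.
\end{equation}
\end{lemma}
\begin{proof}
For the first claim we must bound the evolution of $b^w$ in each norm $\|\cdot\|_{(k)}$ for $|r|\lesssim1$. The commutator of $b^w$ with a monomial of degree $k$ in $(y,D)$ is a sum of operators $(\partial^\gamma b)^w$, $|\gamma|\ge1$, composed with monomials of degree $k-|\gamma|$. For $|\gamma|\ge2$, $(\partial^\gamma b)^w$ is bounded on $L^2$ by \eqref{bbound} and the Calder\'on-Vaillancourt theorem. For $|\gamma|=1$, Taylor's formula gives $\partial^\gamma b=\sum\zeta_jb_j$, where the $b_j$ and all their derivatives are bounded. So the commutator is controlled by $\|\cdot\|_{(k)}$, and Gronwall's inequality applies.

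Now take $\rho=|t-t'|^{1/2}$ and write $S=ST_\rho^*T_\rho$. If $x_t(z)$ is the position of $\Phi_{t,t'}z$, the kernel of $S(t,t')$ at $(y,y')$ is bounded by a multiple of
\[
\rho^{-n}\int(1+|y-x_t(z)|/\rho)^{-n-1}(1+|y'-x|/\rho)^{-n-1}\,d\xi\,dx .
\]
By \eqref{spread}, the $\xi$ integral of the first factor is $O(\rho^{-n})$, and \eqref{disp} follows.
\end{proof}

We say that $G\ge0$ is \emph{$(\rho,\nu)$-temperate} if $G(z)\le C\br{z-z'}_{\rho,\nu}^NG(z')$ for all $z,z'$. Constants in estimates involving $G$ may depend on $C$ and $N$. The basic example is the mass of $g$ in a $\rho\times\nu$ box,
\[
m^N_{\rho,\nu}g(z)=\int\br{z-z'}_{\rho,\nu}^{-N}|T_\rho g(z')|^2\,dz',\qquad\rho\nu\ge1 .
\]

\begin{lemma}\label{lem:weights}
Let $\varphi$ be a window, possibly depending on $z$.
\begin{itemize}
\item[(a)] $|\br{g,\tau_z\varphi_\rho}|^2\lesssim_Nm^N_{\rho,1/\rho}g(z)$ for every $N$.
\item[(b)] If $G$ is $(\rho,\nu)$-temperate and $\sigma,\sigma'\in[1/\nu,\rho]$, then
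\[
\int|\br{g,\tau_z\varphi_\sigma}|^2G(z)\,dz\lesssim\int|T_\sigma g|^2G\approx\int|T_{\sigma'}g|^2G .
\]
\item[(c)] If $G$ is $(\rho,1/\rho)$-temperate, $\Lambda^{-1}\le\rho\le1$ and $|t-t'|\lesssim\rho^2$, then
\[
\int|T_\rho S(t,t')g|^2G\lesssim\int|T_\rho g|^2\,G\circ\Phi_{t,t'} .
\]
\end{itemize}
\end{lemma}
\begin{proof}
We have $\br{g,\tau_z\varphi_\rho}=\br{T_\rho g,T_\rho\tau_z\varphi_\rho}$, and $T_\rho\tau_z\varphi_\rho(z')=O(\br{z-z'}_{\rho,1/\rho}^{-\infty})$. So Cauchy-Schwarz gives (a). The first inequality in (b) follows from (a). So does (c), since $T_\rho S(t,t')g(\Phi_{t,t'}z)=\br{g,\tau_z\tilde\varphi_\rho}$ by Lemma \ref{lem:packet}.

Let $\mathcal G_\sigma$ be the probability density proportional to $e^{-|x|^2/\sigma^2-\sigma^2|\xi|^2}$. Then $|T_\sigma g|^2$ is the convolution of the Wigner function of $g$ with $\mathcal G_\sigma$, whence $|T_\sigma g|^2*\mathcal G_{\sigma'}=|T_{\sigma'}g|^2*\mathcal G_\sigma$. Integrate this against $G$, and note that $G*\mathcal G_\sigma\approx G\approx G*\mathcal G_{\sigma'}$. This completes (b).
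\end{proof}

By (b), we may replace $T_\rho$ in the definition of $m^N_{\rho,\nu}$ by any $T_\sigma$ with $1/\nu\le\sigma\le\rho$. In particular $m^N_{\rho,\nu}$ is, up to constants, increasing in $\rho$ and $\nu$.

\section{Phase space averages and the outline of the proof}\label{sec:outline}
Let $\la$ be a dyadic number with $1\le\la\lesssim c_1\Lambda$. It will be the frequency separation of two waves, which on $M$ meet at angle $\la h^{1/2}$. Put $\kappa_\la=\min(1,\la\kappa)$. For $\alpha\in C_c^\infty(\RR^n)$ define
\[
V_\alpha g(z)=V_\alpha^\la g(z)=\la^{-\frac n2}\Big[\alpha\Big(\frac{D-\xi}\la\Big)g\Big](x).
\]
This equals $\br{g,\tau_z\varphi^\alpha_{1/\la}}$ for a fixed Schwartz function $\varphi^\alpha$. Norms and integrals of $V_\alpha u$ are taken over $(t,z)\in I\times\RR^{2n}$ unless otherwise indicated.

We have no Kakeya-Nikodym information about $f$. For this reason we compare $u$ with an average of free solutions whose data are values of $u$ itself. For $\mu\ge1$ let
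\[
u_\mu(t)=\mu\int_{t-1/\mu}^tS(t,t')u(t')\,dt'.
\]
By (U1), $u(t)-u_\mu(t)=\int_{t-1/\mu}^t(1-\mu(t-t'))S(t,t')f(t')\,dt'$. Hence
\begin{equation}\label{CS}
\begin{aligned}
|V_\alpha u(t)|^2&\le\int_I|V_\alpha S(t,t')f(t')|^2\,dt',\\
|V_\alpha u_\mu(t)|^2&\le\mu\int_{t-1/\mu}^t|V_\alpha S(t,t')u(t')|^2\,dt',\\
|V_\alpha(u-u_\mu)(t)|^2&\le\mu^{-1}\int_{t-1/\mu}^t|V_\alpha S(t,t')f(t')|^2\,dt'.
\end{aligned}
\end{equation}
With $N_0=2n+1$, define
\[
m_\la(t,z)=m^{N_0}_{1,\la}[u(t)](z),\qquad
\mb^N_{\rho,\nu}(t,z)=\la\int_Ie^{-\la|t-t'|}\,m^N_{\rho,\nu}[S(t,t')u(t')](z)\,dt'.
\]
Lemma \ref{lem:weights}(a),(b) show that
\begin{equation}\label{pointwise}
|V_\alpha u|^2\lesssim m_\la\lesssim1,\qquad|V_\alpha u_\la|^2\lesssim\mb^{N_0}_{1,\la}.
\end{equation}
Lemma \ref{lem:weights}(c) and \eqref{lip} show that for $\Lambda^{-1}\le\rho\le1$,
\begin{equation}\label{transport}
\mb^N_{\rho,\nu}(t+r,\Phi_{t+r,t}z)\approx\mb^N_{\rho,\nu}(t,z)\qquad\text{if }|r|\lesssim\min(\rho/\nu,1/\la).
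\end{equation}

\begin{lemma}\label{lem:KN}
For inner trajectories, $\int m_\la(t,z(t))\,dt\lesssim\kappa$. For all trajectories and all $t_1$,
\begin{equation}\label{KNlocal}
\mb^{N_0}_{1,\la}(t_1,z(t_1))\lesssim\la\int e^{-\la|t-t_1|/2}m_\la(t,z(t))\,dt\lesssim\kappa_\la .
\end{equation}
\end{lemma}
\begin{proof}
The first claim follows from (U3), because $\int|T_1g(x,\xi)|^2d\xi$ is a Gaussian average of $|g|^2$ about $x$. The first inequality in \eqref{KNlocal} follows from Lemma \ref{lem:weights}(c) and \eqref{lip}. Since $m_\la\lesssim1$, it remains to bound the middle term by $\la\kappa$. By (U2), up to an error $O(\Lambda^{-\infty})$,
\[
m_\la(t,z)\lesssim\la^{-n}\int_{|z'|\lesssim c_1\Lambda}\br{z-z'}_{1,\la}^{-N_0}m_\la(t,z')\,dz' .
\]
The trajectories through these points $z'$ are inner. We parametrize them by their values at $t_1$ and use \eqref{lip}, obtaining
\[
e^{-\la|t-t_1|/2}m_\la(t,z(t))\lesssim\la^{-n}\int_{\text{inner}}\br{z(t_1)-z'(t_1)}_{1,\la}^{-N_0}m_\la(t,z'(t))\,dz'(t_1)+O(\Lambda^{-\infty}).
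\]
Now integrate in $t$ and apply the first claim.
\end{proof}

\begin{lemma}\label{lem:error}
Let $0<s\le1$, $\mu\ge\la$ and $\beta\in C_c^\infty(\RR^n)$. Then
\[
\iint|V^\la_\beta(u-u_\mu)|^2|V^\la_\beta u|^{2s}\lesssim\mu^{-2}\min(1,\mu\kappa)^s,\qquad\iint|V^1_\beta u|^{2+2s}\lesssim\kappa^s .
\]
\end{lemma}
\begin{proof}
The weight $m_\la(t,\cdot)^s$ is $(1,\la)$-temperate. By \eqref{CS}, \eqref{pointwise} and Lemma \ref{lem:weights}(b),(c), the first integral is at most a multiple of
\[
\mu^{-1}\iint|T_1f(t')(z)|^2\int_{t'}^{t'+1/\mu}m_\la(t,\Phi_{t,t'}z)^s\,dt\,dz\,dt'.
\]
By \eqref{KNlocal}, the mean of $m_\la$ over the inner interval of integration is $O(\min(1,\mu\kappa))$. Jensen's inequality gives the first bound. The second is proved in the same way, with $\la=\mu=1$ and the first line of \eqref{CS}.
\end{proof}

The next two theorems carry the proof. The first reduces matters to transversal interactions.

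\begin{theorem}\label{thm:ao}
There exist $\alpha_0\in C_c^\infty(\RR^n)$ and a finite family $\mathcal F$ of pairs $(\alpha,\beta)$ of $C_c^\infty$ functions with disjoint supports, depending only on $n$, such that for $2<q\le4$,
\begin{equation}\label{ao1}
\|u\|_{L^q}\lesssim\|V^1_{\alpha_0}u\|_{L^q}+\sum_\la\sum_{\mathcal F}\la^{\frac{ns}q}\big\|\min(|V^\la_\alpha u|,|V^\la_\beta u|)\big\|_{L^q}.
\end{equation}
If $n=1$, we also have
\begin{equation}\label{ao2}
\|u\|_{L^4}^4\lesssim\|V^1_{\alpha_0}u\|_{L^4}^4+\sum_\la\sum_{\mathcal F}\la\iint|V^\la_\alpha u|^2|V^\la_\beta u|^2 .
\end{equation}
\end{theorem}

The second is the weighted bilinear estimate.

\begin{theorem}\label{thm:bilinear}
Let $n\ge2$, $(\alpha,\beta)\in\mathcal F$ and $1\le R\le\la$. Let $J\subset I$ be an interval of length at most $R^2\la^{-2}$. Then for every free solution $v$ and every $\e>0$,
\begin{equation}\label{bilinear}
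\int_J\int|V_\alpha v|^2|V_\beta u_\la|^{2s_0}\,dz\,dt\lesssim_\e R^\e\la^{-2}\kappa_\la^{s_0}\|v\|^2 .
\end{equation}
\end{theorem}

\begin{proof}[Proof of \eqref{goal}]
Let $n\ge2$ and $s_0<s<\frac2n$, so that $q<4$. We claim that for small $\e>0$,
\begin{equation}\label{onescale}
\iint\min(|V_\alpha u|,|V_\beta u|)^q\lesssim_\e\la^{-2}\kappa_\la^{s-\e}.
\end{equation}
The set where $|V_\beta u|\le2|V_\beta(u-u_\la)|$ contributes $O(\la^{-2}\kappa_\la^s)$, by Lemma \ref{lem:error}. On the rest we have $|V_\beta u|\le2|V_\beta u_\la|$. For dyadic $H$, let $Y$ be the part of the rest on which $H\le\min(|V_\alpha u|,|V_\beta u|)^2<2H$. It has finite measure. By \eqref{pointwise} and \eqref{KNlocal}, it is empty unless $H\lesssim\kappa_\la$.

Since \eqref{bilinear} is linear in $v$, a $TT^*$ argument turns its loss into a small power of $H$. This is a simple form of $\e$-removal; compare \cite{TV}. Let $\mathcal Ag=\mathbf 1_YV_\alpha S(t,0)g$, and cut $I$ into intervals $J$ of length $R^2\la^{-2}$. Since $|V_\beta u_\la|^2\ge H/4$ on $Y$, \eqref{bilinear} gives $\|\mathbf 1_J\mathcal A\|^2\lesssim R^\e\la^{-2}(\kappa_\la/H)^{s_0}$. This bounds the part of $\mathcal A\mathcal A^*$ coming from equal or adjacent intervals. By \eqref{disp}, the remaining part has kernel $O(R^{-n})$ on $Y\times Y$. Using (U1) and Minkowski's inequality, we get
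\[
H|Y|\le\iint_Y|V_\alpha u|^2\lesssim\|\mathcal A\|^2\lesssim R^\e\la^{-2}(\kappa_\la/H)^{s_0}+R^{-n}|Y| .
\]
Take $R=\min(\la,CH^{-1/n})$ with $C$ large. If $R=\la$, there is only one interval and the last term is absent. Otherwise it can be absorbed on the left. Hence
\[
H^{1+s}|Y|\lesssim\la^{-2}\kappa_\la^{s_0}H^{s-s_0-\e}.
\]
Summing over $H\lesssim\kappa_\la$ proves \eqref{onescale}.

The assumption on $s$ says that $0<2-ns<s$. Choose $\e$ with $2-ns<s-\e$. Then \eqref{ao1}, Lemma \ref{lem:error} and \eqref{onescale} give
\[
\|u\|_{L^q}\lesssim\kappa^{\frac sq}+\sum_\la\big(\la^{ns-2}\min(1,\la\kappa)^{s-\e}\big)^{\frac1q}\lesssim\kappa^{\frac{2-ns}q},
\]
because the terms decay geometrically on both sides of $\la=1/\kappa$.
\end{proof}

\section{Almost orthogonality}\label{sec:ao}
We prove Theorem \ref{thm:ao} with a smooth version of the Whitney decomposition used in \cite{TVV}, \cite{BS17}. Choose $\alpha_0\in C_c^\infty([-1,1]^n)$ whose integer translates sum to $1$, and let
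\[
\Theta(\xi_1,\xi_2)=\sum_{|k_1-k_2|_\infty\le100}\alpha_0(\xi_1-k_1)\alpha_0(\xi_2-k_2).
\]
Then $\Theta=1$ for $|\xi_1-\xi_2|_\infty\le98$ and $\Theta=0$ for $|\xi_1-\xi_2|_\infty>102$. Thus $\Theta(\cdot/2)-\Theta=\Theta(\cdot/2)(1-\Theta)$, and $1-\Theta$ is the sum over $|k_1-k_2|_\infty>100$. Multiplying out, we find
\[
\Theta(\xi_1/2,\xi_2/2)-\Theta(\xi_1,\xi_2)=\sum_{(\alpha,\beta)\in\mathcal F}\ \sum_{k\in2\ZZ^n}\alpha(\xi_1-k)\beta(\xi_2-k)
\]
for a finite family $\mathcal F$ of pairs with disjoint supports. For each $\xi\in\RR^n$, we telescope the functions $\Theta(\frac{\xi_1-\xi}\la,\frac{\xi_2-\xi}\la)$ in $\la$. Writing $u^\la_{\alpha,k}=\alpha(\frac{D-\xi}\la-k)u$, we obtain
\[
u^2=\sum_{|l|_\infty\le100}\ \sum_{k\in\ZZ^n}u^1_{\alpha_0,k}u^1_{\alpha_0,k+l}+\sum_\la\sum_{\mathcal F}\sum_{k\in2\ZZ^n}u^\la_{\alpha,k}u^\la_{\beta,k}.
\]
By (U2), only $\la\lesssim c_1\Lambda$ are needed.

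The $k$th product has spatial frequencies within $O(\la)$ of $2\xi+2\la k$. For such functions $F_k$ we have $\|\sum F_k\|_{L^{q/2}}^{q/2}\lesssim\sum\|F_k\|_{L^{q/2}}^{q/2}$. To see this, insert smooth frequency projections and interpolate between $L^1$ and $L^2$. Now average in $\xi$ over a cube whose side is a multiple of every $2\la$. This turns the sum over $k$ into an integral, and gives
\begin{equation}\label{whitney}
\|u\|_{L^q}^2\lesssim\|V^1_{\alpha_0}u\|_{L^q}^2+\sum_\la\sum_{\mathcal F}\la^{\frac{2ns}q}\|V^\la_\alpha u\,V^\la_\beta u\|_{L^{q/2}} .
\end{equation}
Interpolation between $q=2$ and $q=\infty$ shows that $\la^{ns/q}\|V^\la_\alpha u\|_{L^q}\lesssim\|u\|_{L^q}$. In \eqref{whitney}, write the modulus of each product as the larger factor times the smaller and apply Cauchy-Schwarz. Dividing by $\|u\|_{L^q}$, which is finite, we get \eqref{ao1}.

For \eqref{ao2}, write $\int|u(t)|^4dx$ as an integral over $\xi_1+\xi_2=\xi_3+\xi_4$. Repeat the construction in four variables, with $\Theta$ the sum over $\operatorname{diam}\{k_1,\dots,k_4\}\le100$. After averaging in $\xi$, the term $\Theta$ contributes $O(\|V^1_{\alpha_0}u\|_{L^4}^4)$. Each $\la$ contributes finitely many sums
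\[
\sum_{k\in2\ZZ}\iint u^\la_{\alpha_1,k}u^\la_{\alpha_2,k}\overline{u^\la_{\alpha_3,k}u^\la_{\alpha_4,k}}\,dx\,dt,
\]
where $\supp\alpha_i\subset[k_i-1,k_i+1]$ and $\operatorname{diam}\{k_i\}>100$. Such a sum vanishes unless $|k_1+k_2-k_3-k_4|\le4$. By symmetry assume that $k_1\le k_2$ and $k_3\le k_4$. Then $k_4-k_1$ and $k_2-k_3$ differ by at most $4$, and their sum is at least $98$. So $(\alpha_1,\alpha_4)$ and $(\alpha_2,\alpha_3)$ are pairs with disjoint supports, and we add them to $\mathcal F$. Bound the integrand by $|u^\la_{\alpha_1,k}u^\la_{\alpha_4,k}|^2+|u^\la_{\alpha_2,k}u^\la_{\alpha_3,k}|^2$ and average in $\xi$. This proves \eqref{ao2}.\qed

\section{Proof of Theorem \ref{thm:bilinear}}\label{sec:bilinear}
Throughout this section $n\ge2$.

\subsection{Linear estimates with constant coefficients}
Let $n'=n-1$ and $q_*=\frac{2(n'+2)}{n'}$, so that $\frac2{q_*}+s_0=1$. We use the decoupling theorem of Bourgain and Demeter \cite{BD} in the following weighted form (see \cite{BDguide}). Partition a unit cube of $\RR^{n'}$ into cubes $Q$ of side $1/k$. Let $v_Q=e^{it\Delta/2}g_Q$ with $\supp\widehat{g_Q}\subset3Q$, and let $P=(1+k^{-2}|(t,y-t\xi_0)|)^{-L}$, where $\xi_0$ is the center of the unit cube and $L$ is large. Then
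\begin{equation}\label{BD}
\Big\|\sum_Qv_Q\Big\|^2_{L^{q_*}(P\,dt\,dy)}\lesssim_{\e,L}k^\e\sum_Q\|v_Q\|^2_{L^{q_*}(P\,dt\,dy)} .
\end{equation}

The following lemma is a form of the weighted refined decoupling inequality of \cite{GIOW}, \cite{CIW}, applied to weights which are independent of one spatial variable. We include a proof because we need exactly this form.

\begin{lemma}\label{lem:flat}
Let $A$ be a positive definite $n\times n$ matrix with eigenvalues $\approx1$, and let $\pi$ be the orthogonal projection onto a hyperplane of $\RR^n$. Let $K\ge1$, $\rho>0$, and let $U\ge0$ be a function on $\RR\times\pi\RR^n$ supported in $|t|\le K^2\rho^2$. Set
\[
XU(y,\eta)=(K\rho)^{-n-1}\iint U(t,y')\Big(1+\frac{|y'-\pi(y+tA\eta)|}{K\rho}\Big)^{-N}dy'\,dt .
\]
If $v(t)=e^{-it\br{AD,D}/2}T_{K\rho}^*F$, then
\[
\iiint_{|\eta|\le1/\rho}|T_\rho v(t)(y,\eta)|^2U(t,\pi y)^{s_0}\,dy\,d\eta\,dt\lesssim_{\e,N}K^\e(K\rho)^2\int|F|^2(XU)^{s_0}.
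\]
\end{lemma}
\begin{proof}
By scaling let $\rho=1$, and put $g=T_K^*F$. The weight $XU$ is $(K,1/K)$-temperate, and the kernel of $T_KT_K^*$ decays rapidly on that scale. So we may replace $F$ by $T_Kg$ on the right. For fixed $\eta$, $T_1v(t)(\cdot,\eta)$ is a Gaussian Fourier multiplier applied to $v(t)$. Cut this multiplier into pieces supported on unit cubes. By Lemma \ref{lem:weights}(b), the pieces are bounded in the norm $(\int|T_Kg|^2(XU)^{s_0})^{1/2}$, with summable bounds. So it suffices to prove
\begin{equation}\label{flat}
\iint|v|^2U^{s_0}\,dy\,dt\lesssim K^{2+\e}\int|T_Kg|^2(XU)^{s_0}
\end{equation}
when $\widehat g$ is supported in a set of diameter $O(1)$.

A bounded linear change of variables makes $A$ the identity and $\ker\pi$ the $y_1$ axis. It changes the window of $T_K$, which is harmless by Lemma \ref{lem:weights}(b). The evolution and $T_K$ now both factor, and they act isometrically in $y_1$. Since $U$ and $XU$ do not depend on $(y_1,\eta_1)$, it is enough to prove \eqref{flat} for each slice $g(y_1,\cdot)$. So we work in $\RR^{n'}$, with no projection.

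Fix a large integer $l$, and an integer $k$ with $k^l\approx_lK$. Take a smooth partition of unity subordinate to the doubles of the $k$-adic cubes of side $k^{-l}$. For a $k$-adic cube $Q$ of side $k^{-j}$, $0\le j\le l$, let $v_Q$ be the sum of the pieces of $v$ belonging to the subcubes of $Q$. Let $\xi_Q$ be the center of $Q$, and let $P_Q$ be the probability density proportional to
\[
\big(1+k^{-2j}|t|+k^{-j-1}|y-t\xi_Q|\big)^{-L_j},\qquad L_j=L_{j+1}+n'+2,
\]
with $L_l$ large. Define
\[
\Psi_j=\sum_{Q\text{ of side }k^{-j}}\iint(|v_Q|^{q_*}*P_Q)^{2/q_*}(U*P_Q)^{s_0}.
\]
For any probability density $P$, H\"older's inequality gives
\[
\iint F_1^{2/q_*}F_2^{s_0}\le\iint(F_1*P)^{2/q_*}(F_2*P)^{s_0}.
\]
In particular the left side of \eqref{flat} is $O(\Psi_0)$. If $Q'$ ranges over the children of $Q$, the $P_{Q'}$ are mutually comparable, and $P_Q*P_{Q'}\lesssim P_{Q'}$. So the same inequality lets us replace $P_Q$ by $P_{Q'}$ in $\Psi_j$. After parabolic rescaling, \eqref{BD} says that
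\[
(|v_Q|^{q_*}*P_{Q'})^{2/q_*}\lesssim k^\e\sum_{Q''\text{ child of }Q}(|v_{Q''}|^{q_*}*P_{Q''})^{2/q_*}.
\]
Thus $\Psi_j\lesssim k^\e\Psi_{j+1}$, and $\Psi_0\lesssim K^\e\Psi_l$.

Let $Q$ have side $k^{-l}$, and let $L=N+2n'+1$. We can write $v_Q(t,y)=K^{-n'/2}\br{g,\tau_{(y-t\xi_Q,\xi_Q)}\varphi_K}$, where the Schwartz seminorms of $\varphi$ grow polynomially in $|t|/K^2$. If $L_l$ is large in terms of $L$, Lemma \ref{lem:weights}(a) and the definition of $XU$ give
\begin{align*}
(|v_Q|^{q_*}*P_Q)^{2/q_*}(t,y)&\lesssim k^LK^{-n'}(1+|t|/K^2)^{C_L}\,m^L_{K,1/K}g(y-t\xi_Q,\xi_Q),\\
(U*P_Q)(t,y)&\lesssim k^N(1+|t|/K^2)^{N-L_l}\,XU(y-t\xi_Q,\xi_Q).
\end{align*}
Since $XU$ is temperate, it follows that $\Psi_l\lesssim k^{L+N}K^2\int|T_Kg|^2(XU)^{s_0}$. Taking $l\ge(L+N)/\e$ proves \eqref{flat}, with $2\e$ in place of $\e$.
\end{proof}

\subsection{From one scale to the next}
Let $K$ be large, and put
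\[
C_0=20n,\qquad\nu=\la K^{-3},\qquad\zeta_0=(0,\la e),
\]
where $e\in\RR^n$ and $|e|\approx1$. We consider scales
\begin{equation}\label{range}
K^{C_0}\la^{-1}\le\rho\le K^{-C_0}.
\end{equation}
Define
\[
w^N_\rho(t,z)=\rho^{-n}\mb^N_{\rho,\nu}(t,z+\zeta_0),\qquad
W^N_\rho(t,z)=\rho^{-2}\int_{|t'-t|\le\rho^2}w^N_\rho(t',\Phi_{t',t}z)\,dt'.
\]
So $W^N_\rho$ is the average, over a $\rho\times\rho^2$ tube, of the density of the waves crossing the tube with relative frequency close to $\la e$.

\begin{lemma}\label{lem:step}
Assume \eqref{range}. Let $N'=N+n+1$ and $J_0=\{t:|t-t_0|\le K^2\rho^2/2\}$. For every free solution $v$,
\[
\int_{J_0}\int|T_\rho v(t)|^2\,W^{N'}_\rho(t,\cdot)^{s_0}\,dz\,dt\lesssim_{\e,N}K^\e(K\rho)^2\int|T_{K\rho}v(t_0)|^2\,W^N_{K\rho}(t_0,\cdot)^{s_0}\,dz .
\]
\end{lemma}
\begin{proof}
We may assume that $\e\le1$. Let
\[
\mathcal B=\{|y|\le K^2\rho,\ |\eta|\le1/\rho\},\qquad\mathcal B'=\{\br\zeta_{K^2\rho,1/\rho}\le K^\e\}.
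\]
Fix a trajectory $z_0(t)$. We estimate the integral over $z\in z_0(t)+\mathcal B$, and then average over $z_0$. Put
\[
A=a_{\xi\xi}(t_0,z_0(t_0)),\qquad\vv=a_\xi(t_0,z_0(t_0)+\zeta_0)-a_\xi(t_0,z_0(t_0)).
\]
By convexity $|\vv|\approx\la$. Let $\pi$ be the orthogonal projection onto $\vv^\perp$.

\emph{Step 1: the weight is independent of the direction $\vv$.}
Let $\omega(t,y)=w^{N'}_\rho(t,z_0(t)+(y,0))$. We claim that
\begin{equation}\label{invariance}
\omega(t+r,y+r\vv)\approx\omega(t,y)\quad\text{if }|t-t_0|\le K^2\rho^2,\ |y|\lesssim K^3\rho,\ |r|\lesssim K^3\rho/\la .
\end{equation}
Let $z_0+\zeta$ be the trajectory with $\zeta(t)=(y,0)+\zeta_0$. Between times $t$ and $t+r$ we have $|\zeta-\zeta_0|\lesssim K^3\rho\le1$. By \eqref{symbol}, the spatial part of $\dot\zeta$ is then $\vv+O(1+\la K^2\rho^2)$. Hence by \eqref{range},
\[
\zeta(t+r)=(y+r\vv,0)+\zeta_0+(O(\rho),O(1)).
\]
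Since $|r|\lesssim\rho/\nu\le1/\la$, \eqref{invariance} follows from \eqref{transport} and the fact that $w_\rho^{N'}$ is $(\rho,\nu)$-temperate.

For $t\in J_0$ and $y'\in\vv^\perp$ with $|y'|\le K^2\rho$, define
\[
U(t,y')=\rho^{-2}\int_{|t'-t|\le2\rho^2}\omega(t',y')\,dt',
\]
and let $U=0$ otherwise. A trajectory starting at $z_0(t)+\zeta$ with $\zeta\in\mathcal B$ moves by $O(\rho)$ relative to $z_0$ in time $\rho^2$. Also $1/\rho\le\nu$, and the time shifts in \eqref{invariance} are much smaller than $\rho^2$. So \eqref{invariance} gives
\begin{align}
W^{N'}_\rho(t,z_0(t)+(y,\eta))&\lesssim U(t,\pi y)&&\text{if }(y,\eta)\in\mathcal B,\ t\in J_0,\label{WU}\\
U(t,\pi y)&\lesssim\rho^{-2}\int_{|t'-t|\le3\rho^2}\omega(t',y)\,dt'&&\text{if }|y|\lesssim K^3\rho.\label{Uomega}
\end{align}

\emph{Step 2: tube averages of $U$.}
For $\zeta=(y,\eta)$, let $z_0(t)+\zeta(t)$ be the trajectory with $\zeta(t_0)=\zeta$. Suppose that $\zeta\in\mathcal B'$ and $|t-t_0|\le K^2\rho^2$. Then $|\zeta(t)|\lesssim K/\rho$, so $|y(t)|+|\eta(t)-\eta|\lesssim K^3\rho$. By \eqref{symbol}, $\dot y=A\eta+O(K^3\rho+K^2\rho^{-2}\Lambda^{-1})$. Therefore
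\begin{equation}\label{straight}
\zeta(t)=(y+(t-t_0)A\eta,\eta)+(O(\rho),O(1)).
\end{equation}
Let $X$ be as in Lemma \ref{lem:flat}, with time measured from $t_0$. We claim that
\begin{equation}\label{XW}
XU(\zeta)\lesssim W^N_{K\rho}(t_0,z_0(t_0)+\zeta),\qquad\zeta\in\mathcal B'.
\end{equation}
By \eqref{straight} we may replace the line in the definition of $XU$ by $y(t)$. Apply \eqref{Uomega} at the points $y_1$ with $\pi y_1=y'$ and $|(1-\pi)(y_1-y(t))|\le K\rho$, and average over them. Since $y(t)$ varies by $O(K\rho)$ in time $3\rho^2$, we get
\[
XU(\zeta)\lesssim(K\rho)^{-n-2}\int_{|t-t_0|\le K^2\rho^2}\int_{\RR^n}\omega(t,y_1)\Big(1+\frac{|y_1-y(t)|}{K\rho}\Big)^{-N}dy_1\,dt .
\]
Because $N'=N+n+1$, we have for every $\zeta_2\in\RR^{2n}$
\[
\rho^{-n}\int\br{(y_1,0)-\zeta_2}_{\rho,\nu}^{-N'}\Big(1+\frac{|y_1-y(t)|}{K\rho}\Big)^{-N}dy_1\lesssim\br{(y(t),0)-\zeta_2}_{K\rho,\nu}^{-N}.
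\]
By Lemma \ref{lem:weights}(b), the $y_1$ integral in the bound for $XU(\zeta)$ is thus at most a multiple of $(K\rho)^nw^N_{K\rho}(t,z_0(t)+(y(t),0))$. As $|\eta(t)|\lesssim K/\rho\le\nu$, we may replace $(y(t),0)$ by $\zeta(t)$. This proves \eqref{XW}.

\emph{Step 3: freezing the coefficients.}
Let $\tilde v$ be $v$ in the frame of $z_0(t)$, and let $F=T_{K\rho}\tilde v(t_0)$. Put
\[
v_0(t)=e^{-i(t-t_0)\br{AD,D}/2}T_{K\rho}^*(\mathbf 1_{\mathcal B'}F).
\]
Then $T_\rho(\tilde v-v_0)(t)(\zeta)=\int k(t,\zeta,\zeta')F(\zeta')\,d\zeta'$. We claim that for all $L$,
\begin{equation}\label{kernel}
|k(t,\zeta,\zeta')|\lesssim_{L,\e}K^{-3n}\br{\zeta-\zeta'(t)}_{K\rho,1/\rho}^{-L},\qquad\zeta\in\mathcal B,\ t\in J_0 .
\end{equation}
Without the factor $K^{-3n}$, this follows from Lemma \ref{lem:packet} at scale $K\rho$, its analog for the constant coefficient evolution, and \eqref{straight}. If $\zeta'\notin\mathcal B'$, then \eqref{lip} shows that the bracket is $\gtrsim K^\e$, which supplies the missing factor.

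If $\zeta'\in\mathcal B'$, we compare the two evolutions of $\tau_{\zeta'}\phi_{K\rho}$ in the units of \eqref{bdef}, where $|r|\le K^2$. By \eqref{symbol} and \eqref{bbound}, $b-\frac12\br{A\eta,\eta}$ is a quadratic form with coefficients $O(K^2\rho^2)$, plus a sum $\sum_{|\gamma|=3}\zeta^\gamma b_\gamma$ in which the $b_\gamma$ and their derivatives are $O((\rho\Lambda)^{-1})$. So its quantization maps $\|\cdot\|_{(3)}$ to $L^2$ with norm $O(K^{2-C_0})$. The constant coefficient evolution of the packet has $\|\cdot\|_{(3)}\lesssim K^9$. By Duhamel's formula, $|k|\lesssim K^{13-C_0}\le K^{-6n}$. The geometric mean of this bound and the previous one is \eqref{kernel}.

\emph{Step 4: summation.}
We integrate in $z_0(t_0)\in\RR^{2n}$ and divide by $|\mathcal B|$. This recovers the left side of the lemma. By \eqref{WU}, Lemma \ref{lem:flat} and \eqref{XW}, the terms $v_0$ contribute at most a multiple of
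\[
\frac{|\mathcal B'|}{|\mathcal B|}K^\e(K\rho)^2\int|T_{K\rho}v(t_0)|^2W^N_{K\rho}(t_0,\cdot)^{s_0},
\]
and $|\mathcal B'|/|\mathcal B|\lesssim K^{2n\e}$. For the error, put $z=z_0(t)+\zeta$. By \eqref{kernel} and Cauchy-Schwarz,
\[
|T_\rho(\tilde v-v_0)(t)(\zeta)|^2\lesssim K^{-5n}\int\br{z-\Phi_{t,t_0}z'}_{K\rho,1/\rho}^{-L}|T_{K\rho}v(t_0)(z')|^2\,dz',
\]
and the right side does not otherwise depend on $z_0$. Since $w^{N'}_\rho\lesssim K^nw^N_{K\rho}$, \eqref{lip} gives the crude bound
\[
W^{N'}_\rho(t,z)\lesssim K^{n+2}\br{z-\Phi_{t,t_0}z'}_{K\rho,1/\rho}^N\,W^N_{K\rho}(t_0,z').
\]
Integration in $(t,z)$ costs $K^n(K\rho)^2$. As $K^{-5n}K^{n+2}K^n\le1$, the error is acceptable.
\end{proof}

\subsection{The last scale}
The Kakeya-Nikodym norm enters through the next lemma. It rests on the fact that a transversal wave spends time $O(\rho/\la)$ in a tube of radius $\rho$.

\begin{lemma}\label{lem:cross}
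Assume \eqref{range}, $N\ge2N_0$ and $K^N\ge\la\rho$. Then $W^N_\rho\lesssim_N\rho^{-n-1}\la^{-1}\kappa_\la$.
\end{lemma}
\begin{proof}
Given a trajectory $z(t)$ and an interval $J'$ of length $2\rho^2$, we must show that
\begin{equation}\label{cross}
\int_{J'}\mb^N_{\rho,\nu}(t,z(t)+\zeta_0)\,dt\lesssim\rho\la^{-1}\kappa_\la .
\end{equation}
Suppose first that the trajectory is outer. By (U2) and Lemma \ref{lem:packet}, $T_1S(t,t')u(t')$ is negligible except at distance $\gtrsim\Lambda\ge K^3\nu$ from $z(t)+\zeta_0$. At that point, therefore,
\[
\mb^N_{\rho,\nu}\lesssim\mb^N_{1,\nu}\lesssim K^{-3N/2}\mb^{N_0}_{1,\la}+O(\Lambda^{-\infty})\lesssim(\la\rho)^{-1}\kappa_\la
\]
by \eqref{KNlocal}, and \eqref{cross} follows.

Now let the trajectory be inner. If $z(t)+\zeta(t)$ is any other trajectory, then
\begin{equation}\label{time}
\int_{J'}\br{\zeta(t)-\zeta_0}_{\rho,\nu}^{-N/2}\,dt\lesssim\rho/\la .
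\end{equation}
Indeed, let $c$ be a small constant. If $|\zeta-\zeta_0|\ge c\la$ throughout $J'$, the integral is $O(\rho^2K^{-3N/2})$. Otherwise $|\zeta-\zeta_0|\le2c\la$ throughout $J'$. By \eqref{symbol}, the spatial part of $\dot\zeta$ is then within $O(c\la)$ of a fixed vector of length $\approx\la$, and \eqref{time} again follows.

Let $v$ be a free solution and $t_1\in J'$. By Lemma \ref{lem:weights}(c), for $t\in J'$,
\begin{equation}\label{pullback}
m^N_{\rho,\nu}[v(t)](z(t)+\zeta_0)\lesssim\int\br{\zeta(t)-\zeta_0}_{\rho,\nu}^{-N}\,|T_\rho v(t_1)(z(t_1)+\zeta(t_1))|^2\,d\zeta(t_1).
\end{equation}
By \eqref{time}, the integral of this over $J'$ is $O(\rho\la^{-1}\|v\|^2)$. By (U1),
\[
\mb^N_{\rho,\nu}(t,\cdot)\lesssim\int_Im^N_{\rho,\nu}[S(t,t')f(t')]\,dt'.
\]
So the left side of \eqref{cross} is $O(\rho/\la)$.

It remains to bound it by $\rho\kappa$. Cover $J'$ by intervals $|t-t_1|\le1/\la$, with $1/\la$-separated centers $t_1\in J'$. On such an interval, \eqref{lip} gives $\br{\zeta(t)-\zeta_0}_{\rho,\nu}\gtrsim\br{\zeta(t_1)}_{1,\la}$. Use this for half of the exponent in \eqref{pullback}, and \eqref{time} for the other half. Take $v(t)=S(t,t')u(t')$ and integrate in $t'$. By Lemma \ref{lem:weights}(b) and \eqref{KNlocal}, the interval contributes at most a multiple of
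\[
\rho\la^{-1}\mb^{N_0}_{1,\la}(t_1,z(t_1))\lesssim\rho\int e^{-\la|t-t_1|/2}m_\la(t,z(t))\,dt .
\]
Sum over $t_1$ and apply the first part of Lemma \ref{lem:KN}.
\end{proof}

\subsection{The iteration}
We can now prove \eqref{bilinear}. Fix a large integer $l$, and put
\[
K=R^{1/(l+2C_0)},\qquad\rho_j=K^{C_0+j}\la^{-1}\quad(0\le j\le l).
\]
These scales satisfy \eqref{range}, and $|J|\le K^{2C_0}\rho_l^2$. If $K$ is bounded, then so is $R$, and \eqref{bilinear} follows from $|V_\beta u_\la|^2\lesssim\kappa_\la$. So assume that $K$ is large. Let $N(l)=C_0+l$ and $N(j)=N(j+1)+n+1$. Below, $C$ depends only on $n$.

Split $\alpha$ into $O(K^{nC_0})$ smooth pieces of diameter $O(K^{-C_0})$, located at points $e_i\in\supp\alpha$. Then
\[
|V_\alpha g(z)|^2\lesssim\sum_i|\br{g,\tau_{z+(0,\la e_i)}\varphi^i_{\rho_0}}|^2
\]
with windows $\varphi^i$. Do the same for $\beta$, with points $e'_{i'}$. By \eqref{CS} and Lemma \ref{lem:weights}(a),
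\[
|V_\beta u_\la(t,z)|^2\lesssim\sum_{i'}\mb^{N(0)}_{\rho_0,\nu}(t,z+(0,\la e'_{i'})).
\]
The supports are disjoint, so each $e=e'_{i'}-e_i$ has $|e|\approx1$. For $|t'-t|\le\la^{-2}$ we have $\Phi_{t',t}(z+\zeta_0)=\Phi_{t',t}z+\zeta_0+O(1/\la)$. With \eqref{transport}, this shows that $w^{N(0)}_{\rho_0}\lesssim K^{2C_0}W^{N(0)}_{\rho_0}$. Translate in $z$ and apply Lemma \ref{lem:weights}(b). We find that the left side of \eqref{bilinear} is $O(K^C\la^{-ns_0}\max_eE_0)$, where
\[
E_j=\int_{\dist(t,J)\le\rho_j^2}\int|T_{\rho_j}v(t)|^2\,W^{N(j)}_{\rho_j}(t,\cdot)^{s_0}\,dz\,dt .
\]
Integrating Lemma \ref{lem:step} in $t_0$ gives $E_j\lesssim K^\e E_{j+1}$. Since $(n+1)s_0=2$, Lemma \ref{lem:cross} gives
\[
E_l\lesssim K^{2C_0}\rho_l^2\,(\rho_l^{-n-1}\la^{-1}\kappa_\la)^{s_0}\|v\|^2=K^{2C_0}\la^{-s_0}\kappa_\la^{s_0}\|v\|^2 .
\]
So the left side of \eqref{bilinear} is $O(K^{C+l\e}\la^{-2}\kappa_\la^{s_0}\|v\|^2)$. Finally $K^{C+l\e}\le R^{2\e}$ once $l\ge C/\e$.\qed

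\section{The endpoint in two dimensions}\label{sec:two}
Let $n=1$. To prove \eqref{goal2} we cannot afford to bound each $\la$ separately by $\kappa$. Instead we keep track of the angle at which mass crosses a tube, so that different $\la$ are charged to different parts of that mass. With $C_1$ a large constant, let
\[
\Gamma_\la(y,\eta)=\big(1+|y|+\la^{-\frac12}\dist(|\eta|,[\la/C_1,C_1\la])\big)^{-3}.
\]
This weight is $(1,\la^{1/2})$-temperate, and
\begin{equation}\label{Gamma}
\la^{-\frac32}\br\zeta_{1,\la}^{-3}\lesssim\Gamma_\la(\zeta)\lesssim\br\zeta_{1,\la}^{-3},\qquad\sum_\la\Gamma_\la(y,\eta)\lesssim(1+|y|)^{-2}.
\end{equation}
The next lemma is a localized form of H\"ormander's bilinear $L^2$ estimate \cite{Ho}.

\begin{lemma}\label{lem:L2}
Let $(\alpha,\beta)\in\mathcal F$, and let $v_1,v_2$ be free solutions. Then
\begin{multline*}
\int_{|t-t_0|\le1/\la}\int|V_\alpha v_1|^2|V_\beta v_2|^2\,dz\,dt\\
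\lesssim\la^{-2}\iint\Gamma_\la(z_1-z_2)|T_1v_1(t_0)(z_1)|^2|T_1v_2(t_0)(z_2)|^2\,dz_1\,dz_2 .
\end{multline*}
\end{lemma}
\begin{proof}
Let $\varphi$ be a window and $\rho\ge1/\la$. Estimating the inner product once in space and once in frequency, we get for every $L$
\begin{equation}\label{coef}
|V_\alpha[\tau_{z'}\varphi_\rho](z)|\lesssim_L\big(1+|x-x'|/\rho+\rho\dist(\xi'-\xi,\la\supp\alpha)\big)^{-L}.
\end{equation}
The same holds for $\beta$. For $G\in L^2(\RR^2)$ and $|t-t_0|\le1/\la$, define
\[
\mathcal LG(t,z)=\br{G,\ S(t_0,t)\tau_z\varphi^\alpha_{1/\la}\otimes S(t_0,t)\tau_z\varphi^\beta_{1/\la}},
\]
so that $V_\alpha v_1\,V_\beta v_2=\mathcal L(v_1(t_0)\otimes v_2(t_0))$.

We first show that $\|\mathcal L\|^2\lesssim\la^{-2}$. The kernel of $\mathcal L\mathcal L^*$ is $k_\alpha k_\beta$, where $k_\alpha=V_\alpha[S(t,t')\tau_{z'}\varphi^\alpha_{1/\la}](z)$. By Cauchy-Schwarz, $\int|k_\alpha k_\beta|\,dz\lesssim1$. Suppose that $\rho=|t-t'|^{1/2}\ge1/\la$. Expand $\tau_{z'}\varphi^\alpha_{1/\la}$ by means of $T_\rho^*T_\rho$, apply Lemma \ref{lem:packet}, and use \eqref{coef} at both times. This gives
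\[
|k_\alpha|\lesssim\la\rho\,\big(1+\dist(x,Z_\alpha)/\rho+|\xi-\xi'(t)|/\la\big)^{-L}.
\]
Here $\xi'(t)$ is the frequency of $\Phi_{t,t'}z'$, and $Z_\alpha$ is the set of positions of the points $\Phi_{t,t'}(x',\xi'+\la e)$, $e\in\supp\alpha$. By \eqref{spread}, $Z_\alpha$ and $Z_\beta$ have diameter $O(\la\rho^2)$ and lie at distance $\gtrsim\la\rho^2$ from each other. Hence $\int|k_\alpha k_\beta|\,dz\lesssim(1+\la^2|t-t'|)^{-2}$ in all cases, and Schur's test gives the bound on $\mathcal L$.

Now let $\rho=\la^{-1/2}$ and $F=T_\rho v_1(t_0)\otimes T_\rho v_2(t_0)$. Let
\[
\mathcal R=\{(z_1,z_2):|x_1-x_2|\le C_1,\ \la/C_1\le|\xi_1-\xi_2|\le C_1\la\}.
\]
The part $\mathbf 1_{\mathcal R}F$ contributes $O(\la^{-2}\int_{\mathcal R}|F|^2)$. By Lemma \ref{lem:packet}, the kernel of $\mathcal L(T_\rho^*\otimes T_\rho^*)$ is bounded by the product of two factors as in \eqref{coef}, one for $(\alpha,z_1(t))$ and one for $(\beta,z_2(t))$. Note that $z_1(t)-z_2(t)$ changes by $O(1)$ in time $1/\la$ when it is $O(\la)$. So if $(z_1,z_2)\notin\mathcal R$, one of the two parentheses is $\gtrsim\la^{1/2}$, and the kernel is
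\[
O\big(\la^{-L}\br{z-z_1(t)}_{1,\la}^{-L}\br{z-z_2(t)}_{1,\la}^{-L}\big)\qquad\text{for all }L.
\]
By Cauchy-Schwarz and \eqref{lip}, the rest of $F$ contributes $O(\la^{-4}\int\br{z_1-z_2}_{1,\la}^{-3}|F|^2)$. By \eqref{Gamma}, both contributions are $O(\la^{-2}\int\Gamma_\la(z_1-z_2)|F|^2)$. Finally, Lemma \ref{lem:weights}(b) replaces $T_\rho$ by $T_1$ in each variable.
\end{proof}

\begin{proof}[Proof of \eqref{goal2}]
We use \eqref{ao2}. Its first term is $O(\kappa)$ by Lemma \ref{lem:error}. Put $\mu=\la^{3/2}$. At each point, either $|V_\beta u|\le2|V_\beta u_\mu|$ or $|V_\beta u|\le2|V_\beta(u-u_\mu)|$. Therefore
\begin{multline*}
|V_\alpha u|^2|V_\beta u|^2\lesssim|V_\alpha u_\la|^2|V_\beta u|^2+|V_\alpha(u-u_\la)|^2|V_\beta u_\mu|^2\\
+|V_\alpha u|^2|V_\beta u|\,|V_\beta(u-u_\mu)| .
\end{multline*}
Let $\mathrm I_\la$, $\mathrm{II}_\la$, $\mathrm{III}_\la$ be $\la$ times the integrals of these three terms.

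By \eqref{CS} and Lemma \ref{lem:L2},
\[
\mathrm I_\la\lesssim\int_I\int_I\iint\Gamma_\la(z_1-z_2)|T_1u(t_0)(z_1)|^2|T_1S(t_0,t')f(t')(z_2)|^2\,dz_1\,dz_2\,dt_0\,dt' .
\]
Sum in $\la$ using \eqref{Gamma}, integrate in $z_1$, and apply Lemma \ref{lem:weights}(c) with $\rho=1$. If $x(t_0)$ is the position of $\Phi_{t_0,t'}z$, we get
\[
\sum_\la\mathrm I_\la\lesssim\iint|T_1f(t')(z)|^2\Big(\iint\frac{|u(t_0,y)|^2}{(1+|y-x(t_0)|)^2}\,dy\,dt_0\Big)dz\,dt'\lesssim\kappa .
\]
In the last step, (U2) restricts us to inner trajectories, and (U3) applies.

Next, \eqref{CS}, Lemma \ref{lem:L2}, \eqref{Gamma} and \eqref{KNlocal} give
\[
\mathrm{II}_\la\lesssim\mu\la^{-3}\iint|T_1f(t_0)(z)|^2\,\mb^{N_0}_{1,\la}(t_0,z)\,dz\,dt_0\lesssim\mu\la^{-2}\kappa=\la^{-\frac12}\kappa .
\]
Finally, recall from \S\ref{sec:ao} that $\la\iint|V_\alpha u|^4\lesssim\|u\|_{L^4}^4$. Cauchy-Schwarz and Lemma \ref{lem:error} with $s=1$ give
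\[
\mathrm{III}_\la\lesssim\|u\|_{L^4}^2(\la\kappa/\mu)^{\frac12}=\la^{-\frac14}\kappa^{\frac12}\|u\|_{L^4}^2 .
\]
Summing over dyadic $\la$, we obtain $\|u\|_{L^4}^4\lesssim\kappa+\kappa^{1/2}\|u\|_{L^4}^2$. This proves \eqref{goal2}, and completes the proof of Theorem \ref{thm:main}.
\end{proof}

\end{document}
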